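# Semicontinuity of the singularity spectrum on open intervals, and of spectral pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open interval of length one is a semicontinuity domain for the spectrum, for every deformation of every isolated hypersurface singularity. Varchenko proved this for low weight deformations of quasi-homogeneous singularities. For general deformations, Steenbrink proved the weaker statement for half-open intervals. We also refine the inequality to spectral pairs. For arbitrary polynomials, with no tameness assumption, we show that the spectrum at infinity is semicontinuous on closed unit intervals and bounds the local spectra of each fibre. The main tool is an identity measuring the failure of two vanishing cycle functors to commute.

## 1. Introduction

### 1.1 Notation

Let $f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$ have an isolated critical point. Let $H_f$ be the reduced $n$-th cohomology of its Milnor fibre, with its mixed Hodge structure. Write a rational number as $\beta=n-p+\gamma$, with $p\in\mathbb Z$ and $0<\gamma\le1$, and put
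$$H_f^\beta=\mathrm{Gr}_F^p\,(H_f)_{\exp(-2\pi i\gamma)}.$$
The subscript denotes a generalized eigenspace of the monodromy, which is counterclockwise parallel transport in the cohomology local system.

The *spectrum* $\mathrm{Sp}_f$ contains $\beta$ with multiplicity $\dim H_f^\beta$. The multiset $\mathrm{Spp}_f$ of *spectral pairs* contains $(\beta,w)$ with multiplicity $\dim \mathrm{Gr}^W_{n+w}H_f^\beta$ if $\beta\notin\mathbb Z$, and $\dim \mathrm{Gr}^W_{n+1+w}H_f^\beta$ if $\beta\in\mathbb Z$. So the weights $w$ are centred at $0$.

We write $\mathrm{Sp}_f\,I$ for the number of spectral numbers in a set $I$, and similarly $\mathrm{Spp}_f\,D$. We write $r_f(\alpha)$ for the rank of $N:H_f^\alpha\to H_f^{\alpha+1}$, where $N$ is the logarithm of the unipotent part of the monodromy.

Fix a closed ball $B$ around $0$ in which $f$ has no other critical point. Let $g$ be holomorphic and sufficiently close to $f$ on a fixed neighbourhood of $B$. Let $g_j$ be the germs of $g$ at its critical points in $B$ lying on one fibre $g^{-1}(c)$. A set $I\subset\mathbb R$ is a *semicontinuity domain* if
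$$\mathrm{Sp}_f\,I\ \ge\ \sum_j\mathrm{Sp}_{g_j}I$$
for all such $f,g,c$. For subsets of $\mathbb R\times\mathbb Z$ we use $\mathrm{Spp}$ in the same way.

For a polynomial $P:\mathbb C^{n+1}\to\mathbb C$ with $n\ge1$, take the limit mixed Hodge structure of $H^n_c(P^{-1}(c))$ as $c\to\infty$, with the monodromy along a large counterclockwise circle. The same definitions, now with $0\le\gamma<1$, give the *spectrum at infinity* $\mathrm{Sp}^\infty_P$ and the ranks $r_P^\infty(\alpha)$.

By Poincaré duality, using $H^n$ and $0<\gamma\le1$ instead replaces $\beta$ by $n+1-\beta$. For weakly tame polynomials the spectrum is symmetric [NS], so the two conventions agree. Theorems B and C below are invariant under this reflection, so they hold in either convention.

### 1.2 Previous results

Semicontinuity of the spectrum was conjectured by Arnold [A].

* Varchenko [V2] proved the inequality for open intervals $(\alpha,\alpha+1)$ when $f$ is quasi-homogeneous and the deformation has low weight.
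* Steenbrink [St] proved that half-open intervals $(\alpha,\alpha+1]$ are semicontinuity domains. To my knowledge this is still the best general result. See Kloosterman [K] for a recent problem in which the gap between the two theorems matters.
* Némethi and Sabbah [NS] proved semicontinuity of the spectrum at infinity on half-open intervals, for families of weakly tame functions. Without tameness, Maxim and Messina [MM] proved semicontinuity of $\dim\mathrm{Gr}_F^pH_c^n$ of the general fibre. This is the case $[\alpha,\alpha+1)$ with $\alpha\in\mathbb Z$.
* Borodzik, Némethi and Ranicki [BNR], extending [BN], gave topological proofs of three inequalities for the spectrum mod 2: a local one, one at infinity, and one comparing local spectra with the spectrum at infinity. They require that $e^{2\pi i\alpha}$ is not a monodromy eigenvalue, and that the polynomials are "spectrally tame".

### 1.3 New results

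For $\alpha\in\mathbb R$ and $k,l\in\mathbb Z\cup\{\pm\infty\}$, put
$$D(\alpha;k,l)=\{(\alpha,w):w\le k\}\ \cup\ \big((\alpha,\alpha+1)\times\mathbb Z\big)\ \cup\ \{(\alpha+1,w):w>l\}.$$

**Theorem A.** *Let $\alpha\in\mathbb R$.*

1. *The open interval $(\alpha,\alpha+1)$ is a semicontinuity domain.*
2. *More generally, $D(\alpha;k,l)$ is a semicontinuity domain for spectral pairs if $k\le l$ or $k=l+2$.*

Part 1 is the case $k=-\infty$, $l=+\infty$. Steenbrink's theorem is the case $k=l=-\infty$. For every value of $k-l$ excluded in part 2 there is a counterexample (§7). Summing over $\alpha+2\mathbb Z$ gives the local inequality of [BNR, §4.1] without its eigenvalue hypothesis.

It is remarked in [BN] that semicontinuity does not extend to spectral pairs. It does fail weight by weight, but part 2 shows that the weights can be retained at the endpoints.

**Corollary.** *In any deformation of an ordinary $m$-fold point in $e$ variables, the number of nodes on a nearby fibre is at most Arnold's number*
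$$\#\Big\{k\in\{1,\dots,m-1\}^e:\ \tfrac{em}2-m+1<\textstyle\sum k_i\le\tfrac{em}2\Big\}.$$

*Proof.* The spectrum of the $m$-fold point consists of the numbers $\sum k_i/m$, and that of a node is $\{e/2\}$. Apply Theorem A(1) with $\alpha+1=(\lfloor em/2\rfloor+1)/m$. ∎

For quadruple and quintuple points of surfaces this gives $16$ and $31$, where [K] obtains $17$ and $32$ from half-open intervals. The values $16$ and $31$ are attained ([CG]; see [K, §2]).

**Theorem B.** *For all $\alpha\in\mathbb R$ and all $d$, the function $P\mapsto \mathrm{Sp}_P^\infty[\alpha,\alpha+1]$ is Zariski lower semicontinuous on the space of all polynomials of degree at most $d$ in $n+1\ge2$ variables.*

Moving $\alpha$ slightly gives the same statement for half-open intervals. So for polynomials, Theorem B strengthens the inequality of [NS] and removes the tameness hypothesis.

**Theorem C.** *Let $P$ be any polynomial in $n+1\ge 2$ variables. Let $g_j$ be its germs at the isolated critical points lying on one fibre. For all $\alpha\in\mathbb R$,*
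$$\mathrm{Sp}_P^\infty(\alpha,\alpha+1]\ \ge\ \sum_j\mathrm{Sp}_{g_j}(\alpha,\alpha+1],$$
$$\mathrm{Sp}_P^\infty(\alpha,\alpha+1)+r_P^\infty(\alpha)\ \ge\ \sum_j\big(\mathrm{Sp}_{g_j}(\alpha,\alpha+1)+r_{g_j}(\alpha)\big).$$

In contrast with Theorem A, the plain open-interval inequality is false in the settings of Theorems B and C (§7).

Unlike the proofs in [BNR], ours are Hodge-theoretic. They identify the drop of the spectrum on an open interval with a Hodge number of an iterated vanishing cycle module; see (9). Iterated vanishing cycles also underlie the work on Steenbrink's conjecture in [Sa2, GLM]. Our twist by a rank one local system is a form of Varchenko's device of adding a power of a new variable.

## 2. Conventions and standard facts

"Module" means algebraic mixed Hodge module [Sa1]. The symbols $\psi_t,\phi_t$ denote the **unipotent** nearby and vanishing cycle functors, normalized to preserve modules. We say *full* nearby or vanishing cycles when all eigenvalues are included. We use the following facts from [Sa1]; for (M3) see also [Sch, DMST].

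**(M1)** Nearby and vanishing cycles are exact and commute with projective direct images. They coincide for eigenvalues other than $1$. If $i$ is the inclusion of $\{t=0\}$, then
$$i^*M=[\psi_tM\xrightarrow{\rm can}\phi_tM],\qquad i^!M=[\phi_tM\xrightarrow{\rm var}\psi_tM(-1)],$$
in degrees $-1,0$ and $0,1$ respectively. Both composites of can and var equal $N$. For the $!$-extension of a module on $\{t\ne0\}$, can is an isomorphism. For the $*$-extension, var is an isomorphism.

**(M2)** The functor $i^*$ does not raise weights, and $i^!$ does not lower them.

**(M3)** Let $\Delta^*$ be a punctured disc and $Y$ a manifold. The full nearby cycles of an admissible variation of mixed Hodge structure on $\Delta^*\times Y$ form a variation on $Y$. Its fibre at $u$ is the limit mixed Hodge structure of the restriction to $\Delta^*\times\{u\}$. This limit has the same numbers $\dim\mathrm{Gr}_F^p$ as the original variation.

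We also use Artin's vanishing theorem and the following elementary fact.

**(V)** If a perverse sheaf $\mathcal F$ on a connected Riemann surface $C$ has a zero stalk, then $H^{-1}(C,\mathcal F)=0$.

Indeed, $\mathcal H^{-1}\mathcal F$ is locally constant off a discrete set and has no nonzero section with discrete support. So a section vanishing near one point is zero.

**Twists.** For rational $a\in[0,1)$, put $K=\mathbb Q(e^{2\pi ia})\subset\mathbb C$. Let $s$ be the coordinate on $\mathbb G_m$, and let $L_a$ be the rank one $K$-local system on $\mathbb G_m$ with monodromy $e^{2\pi ia}$. It is a polarizable rational variation of type $(0,0)$ with a $K$-action. Everything obtained functorially from a module tensored with $L_a$ inherits this action, and the exact sequences below are $K$-linear.

For a complex $H$ of mixed Hodge structures with a $K$-action, put
$$h(H)=\sum_{i,p}(-1)^i\dim\mathrm{Gr}_F^p\big(H^i(H)\otimes_K\mathbb C\big)\,y^p\ \in\mathbb Z[y^{\pm1}].$$
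Without a twist, take $K=\mathbb Q$. The invariant $h$ is additive, and $h(H(-1))=y\,h(H)$. We write $[\ \cdot\ ]_p$ for the coefficient of $y^p$. Inequalities between Laurent polynomials are coefficientwise.

Put $s_0=s$ and $s_\infty=1/s$. For a module $R$ on $\mathbb G_m$, define
$$E(R)=h\big(R\Gamma_c(\mathbb G_m,R)\big),\qquad A_x(R)=h(\psi_{s_x}R)\quad(x=0,\infty).$$

**Lemma 1.** *We have $E(R)+(y-1)A_\infty(R)\ge0$.*

*Proof.* Let $R_!$ be the extension of $R$ by zero to $\mathbb A^1$. By (M1), the stalk at $\infty$ of its $*$-extension to $\mathbb P^1$ has $h=(y-1)A_\infty(R)$. So the expression equals $h(R\Gamma(\mathbb A^1,R_!))$. This complex is concentrated in degree $0$, by Artin vanishing and (V). ∎

## 3. A commutator identity

**Lemma 2.** *Let $s,t$ be functions on a smooth surface that define smooth curves meeting transversally in exactly one point. For every module $M$,*
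$$h(\phi_t\phi_sM)-h(\phi_s\phi_tM)=y\,\big(h(\psi_t\psi_sM)-h(\psi_s\psi_tM)\big).$$

*Proof.* Put
$$\begin{aligned}
X_0&=h(\phi_t\phi_sM)-h(\phi_s\phi_tM),\\
X_1&=h(\psi_t\phi_sM)+h(\phi_t\psi_sM)-h(\psi_s\phi_tM)-h(\phi_s\psi_tM),\\
X_2&=h(\psi_t\psi_sM)-h(\psi_s\psi_tM).
\end{aligned}$$
The $*$-restriction of $M$ to the point can be computed through either curve. By (M1), equality of the two results gives
$$X_0-X_1+X_2=0.$$
The same argument for the $!$-restriction gives
$$X_0-yX_1+y^2X_2=0.$$
Subtracting $y$ times the first equation from the second gives $(1-y)(X_0-yX_2)=0$. Hence $X_0=yX_2$. ∎

Let $T$ be a smooth curve with a point $o$. After shrinking $T$, choose a function $t$ whose only zero is a simple zero at $o$. Below, $u$ denotes a general point of $T$ near $o$.

Let $\mathcal M$ be a module on $\mathbb G_m\times T$, and let $\overline{\mathcal M}$ be its extension by zero to $\mathbb P^1\times T$. Write $\mathcal M_u$ and $\mathcal M_o$ for the $*$-restrictions to the fibres, shifted by $[-1]$. Assume that $\mathcal M_o$ is a module. For $x=0,\infty$, put
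$$\mathcal P_x=\psi_{s_x}\overline{\mathcal M},\qquad c_x=h(i_x^*\phi_t\overline{\mathcal M}),\qquad R=\phi_t\mathcal M.$$
Here $\mathcal P_x$ is a module on $T$, and $R$ is a module on $\mathbb G_m$. Write
$$\Delta E=E(\mathcal M_u)-E(\mathcal M_o),\qquad \Delta A_x=A_x(\mathcal M_u)-A_x(\mathcal M_o).$$
We impose the following condition.

**(U)** The local monodromies around $o$ of $\mathcal P_0$, of $\mathcal P_\infty$ and of the cohomology of $\mathrm{pr}_{T!}\mathcal M$ are unipotent.

These monodromies are always quasi-unipotent, so (U) holds after a base change ramified at $o$.

**Proposition 3.** *Under (U),*
$$\Delta E=E(R)+c_0+c_\infty,\tag{1}$$
$$c_x=h(\phi_t\mathcal P_x)-y\,\Delta A_x+(y-1)A_x(R)\qquad(x=0,\infty).\tag{2}$$

*Proof.* Put $\mathcal E=\mathrm{pr}_{T!}\mathcal M=\mathrm{pr}_{T*}\overline{\mathcal M}$. By base change, (U) and (M3), we have $h(\psi_t\mathcal E)=E(\mathcal M_u)$. By base change and (M1), we have $h(\psi_t\mathcal E)-h(\phi_t\mathcal E)=E(\mathcal M_o)$. Hence
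$$\Delta E=h(\phi_t\mathcal E)=h\big(R\Gamma(\mathbb P^1,\phi_t\overline{\mathcal M})\big).$$
Decomposing $\mathbb P^1$ into $\mathbb G_m$, $0$ and $\infty$ gives (1).

For (2), apply Lemma 2 to $\overline{\mathcal M}$ at the point $(x,o)$. Three of its four terms are known:

* $\phi_t\phi_{s_x}\overline{\mathcal M}\cong\phi_t\mathcal P_x$, because $\overline{\mathcal M}$ is an extension by zero.
* $h(\psi_t\psi_{s_x}\overline{\mathcal M})=A_x(\mathcal M_u)$, by (U) and (M3).
* $h(\psi_{s_x}\psi_t\overline{\mathcal M})=A_x(\psi_t\mathcal M)=A_x(\mathcal M_o)+A_x(R)$, by (M1).

Therefore
$$h(\phi_{s_x}\phi_t\overline{\mathcal M})=h(\phi_t\mathcal P_x)-y\,\Delta A_x+yA_x(R).$$
By (M1), $c_x=h(\phi_{s_x}\phi_t\overline{\mathcal M})-A_x(R)$. This gives (2). ∎

## 4. One polynomial, and the proof of Theorem C

For a polynomial $P$ in $n+1\ge2$ variables, put
$$M_P={}^pH^0\big(P_!\,\mathbb Q^H[n+1]\big).$$
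This is a module on $\mathbb A^1$. Generically it is the shifted variation with fibres $H_c^n(P^{-1}(c))$. Let $\mathrm{Sp}^0_P$ and $r^0_P$ be the spectrum and ranks of its full vanishing cycles at $s=0$, defined as for $H_f$.

**Lemma 4.** *We have $R\Gamma_c(\mathbb A^1,M_P)=0$. The full vanishing cycles of $M_P$ at $0$ contain $\bigoplus_jH_{g_j}$ as a direct summand, compatibly with monodromy. Here the $g_j$ are the germs of $P$ at its isolated critical points on $P^{-1}(0)$.*

*Proof.* A perverse sheaf on $\mathbb A^1$ has compactly supported cohomology only in degrees $0$ and $1$. So the perverse Leray spectral sequence degenerates, and $H^i_c(\mathbb A^1,M_P)$ is a subquotient of $H_c^{n+1+i}(\mathbb A^{n+1})$. This group vanishes for $i\le1$, since $n\ge1$.

Factor $P=\bar P\circ j$, with $j$ an open embedding and $\bar P$ projective. The vanishing cycles of $M_P$ are the degree $0$ hypercohomology of the vanishing cycles of $j_!\mathbb Q^H[n+1]$ along $\bar P$. Each isolated critical point is an isolated point of their support, and so contributes a direct summand. ∎

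**Proposition 5.** *Let $\alpha=n-p+a$, with $p\in\mathbb Z$ and $a\in[0,1)$ rational. Then*
$$[E(M_P\otimes L_a)]_p=\mathrm{Sp}_P^\infty[\alpha,\alpha+1)-\mathrm{Sp}^0_P(\alpha,\alpha+1].\tag{3}$$
*Moreover,*
$$[A_\infty(M_P\otimes L_a)]_p=\mathrm{Sp}_P^\infty\{\alpha\},\qquad\text{and}\qquad [A_0(M_P\otimes L_a)]_p=\mathrm{Sp}_P^0\{\alpha\}\ \text{ if }a\neq0.\tag{4}$$

*Proof.* Twisting by $L_a$ turns the eigenvalue $e^{-2\pi ia}$ into $1$. This gives (4).

For a module $M$ on $\mathbb G_m$ and $x=0,\infty$, let $\nu_x^\gamma$ be the polynomial $\sum_q\dim\mathrm{Gr}_F^q\cdot y^q$ of the $e^{-2\pi i\gamma}$-part of the full nearby cycles at $x$. At both points, monodromy is taken counterclockwise in $s$. We claim that
$$E(M\otimes L_a)-E(M)=(y-1)\Big(\sum_{0\le\gamma<a}\nu_\infty^\gamma-\sum_{0<\gamma\le a}\nu_0^\gamma\Big).\tag{5}$$
The argument is a degree computation of the kind used in [DS].

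Both sides are additive in $M$ and vanish for modules with finite support. So we may assume that $M$ is the extension by zero of $V[1]$. Here $V$ is a polarizable variation of Hodge structure on $U=\mathbb P^1\setminus\Sigma$, and $0,\infty\in\Sigma$.

Let $\mathcal V^{>b}$ be the Deligne extension whose residues have eigenvalues in $(b,b+1]$. The Hodge filtration extends to it by subbundles [Sch]. The filtered complex
$$\mathcal V^{>0}\longrightarrow\Omega^1(\log\Sigma)\otimes\mathcal V^{>0}$$
computes $H_c^*(U,V)$ with its Hodge filtration, and its spectral sequence degenerates [Sa1, 3.11 and 2.14]. Put
$$\delta=\sum_q\deg(\mathrm{Gr}_F^q\mathcal V^{>0})\,y^q,\qquad \rho=\sum_q\operatorname{rk}(\mathrm{Gr}_F^q\mathcal V^{>0})\,y^q.$$
Riemann–Roch gives
$$E(M)=(y-1)\delta+\big((|\Sigma|-1)y-1\big)\rho.$$

The connection of $L_a\otimes_K\mathbb C$ is $d-a\,ds/s$. So twisting leaves $\rho$ unchanged. It replaces the lattice $\mathcal V^{>0}$ by $\mathcal V^{>a}$ at $0$, and by $\mathcal V^{>-a}$ at $\infty$. The first change lowers $\delta$ by $\sum_{0<\gamma\le a}\nu_0^\gamma$. The second raises it by $\sum_{0\le\gamma<a}\nu_\infty^\gamma$. This proves (5).

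Now take $M=M_P$. For $0<\gamma\le1$, let $v^\gamma$ be the analogous polynomial for the full vanishing cycles at $0$. Thus $v^\gamma=\nu_0^\gamma$ for $\gamma<1$. By (M3),
$$\sum_{0\le\gamma<1}\nu_0^\gamma=\sum_{0\le\gamma<1}\nu_\infty^\gamma.\tag{6}$$
Lemma 4, (M1) and (6) give
$$E(M_P)=-h(i_0^*M_P)=\nu_0^0-v^1=\sum_{0\le\gamma<1}\nu_\infty^\gamma-\sum_{0<\gamma\le1}v^\gamma.$$
Adding (5), we obtain
$$E(M_P\otimes L_a)=\Big(\sum_{a\le\gamma<1}\nu_\infty^\gamma+y\sum_{0\le\gamma<a}\nu_\infty^\gamma\Big)-\Big(\sum_{a<\gamma\le1}v^\gamma+y\sum_{0<\gamma\le a}v^\gamma\Big).$$
The coefficient of $y^p$ is (3). ∎

**Proof of Theorem C.** We may assume that the fibre is $P^{-1}(0)$. By Lemma 4 it suffices to prove the inequalities with $\mathrm{Sp}_P^0$ and $r_P^0$ on the right. An irrational $\alpha$ can be replaced by a nearby rational number without changing either side. So write $\alpha=n-p+a$ as above, and put $R=M_P\otimes L_a$.

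By (3) and (4), the coefficient of $y^p$ in Lemma 1 is
$$\mathrm{Sp}_P^\infty(\alpha,\alpha+1]-\mathrm{Sp}^0_P(\alpha,\alpha+1].$$
This proves the first inequality.

For the second, consider $N_x:\psi_{s_x}R\to\psi_{s_x}R(-1)$. By strictness,
$$[h(\ker N_\infty)]_p=\mathrm{Sp}^\infty_P\{\alpha\}-r^\infty_P(\alpha).\tag{7}$$

*Case $a\neq0$.* Let $J$ be the intermediate extension of $R$ to $\mathbb P^1$. Then $i_x^*J=(\ker N_x)[1]$ and $i_x^!J=(\operatorname{coker}N_x)[-1]$. Thus
$$h(R\Gamma(\mathbb P^1,J))=E(R)-h(\ker N_0)-h(\ker N_\infty).$$
By Artin vanishing on $\mathbb P^1\setminus\{0\}$, the group $H^{-1}(\mathbb P^1,J)$ embeds in $\ker N_0$, and $H^1(\mathbb P^1,J)$ is a quotient of $\operatorname{coker}N_0$. Hence
$$0\le h(H^0(\mathbb P^1,J))\le E(R)-h(\ker N_\infty)+h(\operatorname{coker}N_0).$$
We have $[h(\operatorname{coker}N_0)]_p=\mathrm{Sp}_P^0\{\alpha+1\}-r_P^0(\alpha)$. Together with (3) and (7), this gives the inequality.

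*Case $a=0$.* Since $R\Gamma_c(\mathbb A^1,M_P)=0$, restriction to infinity identifies $H^{-1}(\mathbb A^1,M_P)$ with $\ker N_\infty$. By (V), applied to the extension by zero of $M_P|_{\mathbb G_m}$, this group embeds in $H^{-1}i_0^*M_P=\ker(\mathrm{can})$. So
$$\nu_0^0-h(\ker N_\infty)\ge h(\operatorname{im}\mathrm{can}).$$
The image of can contains the image of $N$ on $\phi_sM_P$. Hence the coefficient of $y^p$ on the right is at least $r_P^0(\alpha)$. Add $\sum_{0<\gamma<1}\nu_0^\gamma$ to both sides, take the coefficient of $y^p$, and use (6) and (7). ∎

## 5. Families, and the proof of Theorem B

We use the following reduction twice. Suppose an invariant is constant on each piece of a finite partition of a variety $Z$ into irreducible locally closed sets. To compare its value at $z$ with its values in a Zariski neighbourhood, it suffices to treat morphisms $(T,o)\to(Z,z)$ from smooth curves and to compare $o$ with a general point $u$. Indeed, every piece whose closure contains $z$ contains the image of $T\setminus\{o\}$ for some such morphism. We are free to replace $T$ by a cover ramified at $o$.

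Let $(P_u)_{u\in T}$ be an algebraic family of polynomials. Define
$$\Phi:\mathbb A^{n+1}\times T\to\mathbb A^1\times T,\qquad\Phi(x,u)=(P_u(x),u).$$
Let $i$ and $\kappa$ be the inclusions of $\{t=0\}$ and $\{t\ne0\}$. Put
$$M'={}^pH^0\big(\Phi_!\mathbb Q^H[n+2]\big),\qquad M=\operatorname{im}(\kappa_!\kappa^*M'\to M').$$

**Lemma 6.** *We have $M_o=M_{P_o}$, and $M_u=M_{P_u}$ for general $u$.*

*Proof.* Since $\Phi$ is affine, $\Phi_!\mathbb Q^H[n+2]$ lies in perverse degrees $\ge0$. The functor $i^*$ has perverse amplitude $[-1,0]$. So base change gives ${}^pH^{-1}i^*M'=M_{P_o}$. Applying $i^*$ to
$$0\to M\to M'\to i_*\,{}^pH^0i^*M'\to0$$
shows that ${}^pH^{-1}i^*M=M_{P_o}$ and ${}^pH^0i^*M=0$. The same argument applies at a general $u$, where ${}^pH^0i_u^*M'$ already vanishes. ∎

Given $a$, we apply §3 to $\mathcal M=M\otimes L_a$ on $\mathbb G_m\times T$. We first pull the family back to a ramified cover so that (U) holds.

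**Proof of Theorem B.** Let $Y$ be an irreducible variety of polynomials. The groups $H^n_c(P^{-1}(c))$ form an admissible variation on a dense open subset of $\mathbb A^1\times Y$. By (M3), $\mathrm{Sp}^\infty_P$ is constant on a dense open subset of $Y$. By Noetherian induction, the reduction above applies. So it suffices to treat a family over $(T,o)$, and we may assume that $\alpha=n-p+a$ is rational.

Subtract one general constant from all the $P_u$. This does not change their spectra at infinity. Near $(0,o)$, the complex $\Phi_!\mathbb Q$ is now constructible for the strata $\{t=0\}$ and $\{t\neq0\}$. This remains true after the base change that achieves (U).

Near $(0,o)$, the perverse sheaf underlying $M$ is therefore pulled back from the $t$-disc. It follows that $\mathrm{Sp}^0_{P_o}$ and $\mathrm{Sp}^0_{P_u}$ are empty. Also, $\overline{\mathcal M}$ is locally an external product with the extension by zero of $L_a[1]$, so $c_0=0$.

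Proposition 3 now gives
$$\Delta E+y\,\Delta A_\infty=h(\phi_t\mathcal P_\infty)+\big(E(R)+(y-1)A_\infty(R)\big).$$
The first term on the right is nonnegative because $\phi_t\mathcal P_\infty$ is a mixed Hodge structure. The second is nonnegative by Lemma 1. By (3) and (4), the coefficient of $y^p$ on the left is
$$\mathrm{Sp}^\infty_{P_u}[\alpha,\alpha+1]-\mathrm{Sp}^\infty_{P_o}[\alpha,\alpha+1].\qquad∎$$

## 6. Proof of Theorem A

We use the following standard properties [AGV, SS, V1].

* For eigenvalues other than $1$, the weight filtration of $H_f$ is the monodromy filtration centred at $n$.
* Spectral pairs are symmetric under $(\beta,w)\mapsto(n+1-\beta,-w)$.
* Adding the square of a new variable replaces $(\beta,w)$ by $(\beta+\frac12,w)$.
* Spectral pairs are constant in $\mu$-constant families.

By adding squares we may assume that $n\ge1$ and $\alpha\notin\mathbb Z$. As before, it suffices to treat rational $\alpha$. So let $\alpha=n-p+a$ with $0<a<1$, and put $\lambda=e^{-2\pi ia}$.

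### Step 1. Reduction to an algebraic family

Let $\mu$ be the Milnor number of $f$, and fix $d>(n+1)\mu(\mu+2)$. By finite determinacy, we may change coordinates so that $f$ is its $(\mu+1)$-jet plus a general form $f_d$ of degree $d$. Then $f_d$ has an isolated critical point. By Bertini's theorem, $0$ is the only singular point of $f^{-1}(0)\subset\mathbb C^{n+1}$. Put
$$Z=\{f+q:\deg q<d\}.$$

Let $g$ be close to $f$. Its critical values are small, so we may replace $g$ by $g-c$ and assume $c=0$. The critical points $x^{(j)}$ on $g^{-1}(0)$ are close to $0$. There are at most $\mu$ of them, and each has Milnor number at most $\mu$.

Let $q$ be the remainder of $g-f$ on successive division by the one-variable polynomials
$$\prod_j(x_i-x_i^{(j)})^{\mu+2},\qquad 0\le i\le n.$$
Then $\deg q<d$. By the Cauchy–Hermite formula on a fixed polydisc, $q\to0$ as $g\to f$. The functions $f+q$ and $g$ have the same $(\mu+1)$-jet at each $x^{(j)}$, so their germs there are right equivalent.

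It therefore suffices to prove the inequality for all $P\in Z$ near $f$, summing over all singular points of $P^{-1}(0)$.

The critical locus is finite over $Z$. Over a dense open subset of any irreducible subvariety of $Z$, the singular points of the zero fibres form an étale cover with locally constant Milnor numbers. Their spectral pairs are constant there. By the reduction in §5, we need only treat a family $(P_u)_{u\in T}$ in $Z$ with $P_o=f$. Let $M$ and $\mathcal M$ be as in §5, with (U) satisfied.

### Step 2. Open intervals

As in [St], compactify the fibres of $\Phi$ in $\mathbb P^{n+1}$. The divisor at infinity is $\{f_d=0\}\times\mathbb A^1\times T$, which is smooth over $\mathbb A^1\times T$. The compactified family is smooth over $\mathbb A^1\times T$ along this divisor. This has three consequences.

1. There are no vanishing cycles at infinity. So the full vanishing cycles of $M_{P_u}$ at $0$ are exactly the sum of the Milnor cohomologies of the singular points of $P_u^{-1}(0)$. The same holds at $o$.
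2. The compactified total space and its divisor at infinity are smooth over $T$. Hence $\phi_t\Phi_!\mathbb Q=0$. So $M=M'$, $\phi_tM=0$ and $R=0$.
3. The critical values of $P_u$ are bounded for $u$ near $o$. So near $(\infty,o)$, the module $M$ is a shifted variation on the complement of $\{s=\infty\}$. Thus $\phi_t\overline{\mathcal M}$ vanishes at $\infty$, and $\mathrm{Sp}^\infty_{P_u}=\mathrm{Sp}^\infty_{P_o}$ by (M3).

In particular, $\phi_t\overline{\mathcal M}$ is supported at $s=0$. Equations (1) and (3) give
$$\Delta E=c_0=h(\phi_t\overline{\mathcal M}),\qquad[\Delta E]_p=\mathrm{Sp}_f(\alpha,\alpha+1]-\mathrm{Sp}^0_{P_u}(\alpha,\alpha+1].\tag{8}$$

Write $\mathcal P=\mathcal P_0$. By (2), $\Delta E+y\,\Delta A_0=h(\phi_t\mathcal P)$. By (4),
$$[y\,\Delta A_0]_p=\mathrm{Sp}^0_{P_u}\{\alpha+1\}-\mathrm{Sp}_f\{\alpha+1\}.$$
The contributions of the endpoint $\alpha+1$ cancel, and we obtain
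$$\boxed{\ \mathrm{Sp}_f(\alpha,\alpha+1)-\mathrm{Sp}^0_{P_u}(\alpha,\alpha+1)=[h(\phi_t\mathcal P)]_p\ }\tag{9}$$
The right side is a Hodge number of a mixed Hodge structure, so it is nonnegative. This proves part 1.

### Step 3. Two comparison maps

Put $H_o=\psi_s\mathcal M_o$ and $H_u=\psi_s\mathcal M_u$. After applying $\otimes_K\mathbb C$, these are the $\lambda$-parts of the Milnor cohomology of $f$ and of the singular points of $P_u^{-1}(0)$. By (M3), $H_u$ is the general fibre of $\mathcal P$. The general fibre of $W_{m+1}\mathcal P$ is $W_mH_u$.

We claim that there are morphisms of mixed Hodge structures, commuting with $N$,
$$H^{-1}i_o^*\mathcal P\hookrightarrow H_o,\qquad H_o(-1)\twoheadrightarrow H^1i_o^!\mathcal P.\tag{10}$$

Since $\phi_t\mathcal M=0$, (M1) gives exact sequences
$$0\to i_*\mathcal M_o\to\kappa_!\kappa^*\mathcal M\to\mathcal M\to0,\qquad0\to\mathcal M\to\kappa_*\kappa^*\mathcal M\to i_*\mathcal M_o(-1)\to0.$$
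Apply the exact functor $\psi_s$ to both. Then apply $i_o^*$ to the first and $i_o^!$ to the second. The connecting homomorphisms are the maps in (10). They are respectively injective and surjective provided that
$$H^{-1}i_o^*\psi_s\kappa_!\kappa^*\mathcal M=0,\qquad H^1i_o^!\psi_s\kappa_*\kappa^*\mathcal M=0.$$

Both statements can be checked on the underlying perverse sheaves. Let $C=\{s=\varepsilon,\ |t|<\eta\}$, with $0<\varepsilon\ll\eta\ll1$. The first group is a direct summand of
$$H^{-1}\big(C,(\kappa_!\kappa^*\mathcal M)|_C[-1]\big).$$
The coefficient complex is perverse on $C$ and has zero stalk at $t=0$. So this group vanishes by (V). The second statement is Verdier dual to the first one for $\mathbb D\mathcal M$. This proves (10).

### Step 4. The case $k\le l$

Put
$$\mathcal P'=W_{n+k+1}\mathcal P,\qquad\mathcal P''=\mathcal P/W_{n+l+1}\mathcal P.$$
By (M1) there are exact sequences
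$$0\to H^{-1}i_o^*\mathcal P'\to\psi_t\mathcal P'\to\phi_t\mathcal P',\qquad\phi_t\mathcal P''\to\psi_t\mathcal P''(-1)\to H^1i_o^!\mathcal P''\to0.$$

The structure $H^{-1}i_o^*\mathcal P'$ embeds in $H^{-1}i_o^*\mathcal P$. It has weights at most $n+k$, by (M2). By (10) it embeds in $W_{n+k}H_o$.

The structure $H^1i_o^!\mathcal P''$ is a quotient of $H^1i_o^!\mathcal P$. It has weights at least $n+l+3$, by (M2). By (10) it is a quotient of $(H_o/W_{n+l}H_o)(-1)$.

By (U) and (M3), $\psi_t\mathcal P'$ and $\psi_t\mathcal P''$ have the same $h$ as the general fibres of $\mathcal P'$ and $\mathcal P''$. Hence
$$h(W_{n+k}H_u)\le h(W_{n+k}H_o)+h(\phi_t\mathcal P'),$$
$$y\,h(H_u/W_{n+l}H_u)\le y\,h(H_o/W_{n+l}H_o)+h(\phi_t\mathcal P'').$$
Since $k\le l$ and $\phi_t$ is exact,
$$h(\phi_t\mathcal P')+h(\phi_t\mathcal P'')\le h(\phi_t\mathcal P).$$

For $H=H_o$ or $H_u$, the coefficient of $y^p$ in
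$$h(W_{n+k}H)+y\,h(H/W_{n+l}H)\tag{11}$$
counts the spectral pairs in $D(\alpha;k,l)$ that lie over the two endpoints. We have shown that this count increases from $o$ to $u$ by at most $[h(\phi_t\mathcal P)]_p$. By (9), the count over the open interval decreases by exactly that amount. This proves the case $k\le l$.

### Step 5. The case $k=l+2$

The symmetry of spectral pairs exchanges $D(\alpha;k,k-2)$ and $D(n-\alpha;1-k,-1-k)$. So we may assume $k\le0$.

Then $N:W_{n+k}H\to (W_{n+k-2}H)(-1)$ is surjective, because $W$ is the monodromy filtration centred at $n$. So (11) equals $h(W_{n+k}\ker N)+y\,h(H)$. The number of pairs in $D(\alpha;k,k-2)$ is therefore the number of spectral numbers in $(\alpha,\alpha+1]$, plus $[h(W_{n+k}\ker N)]_p$. By (8), it remains to show that
$$h\big(W_{n+k}\ker(N|H_u)\big)\le h\big(W_{n+k}\ker(N|H_o)\big)+h(\phi_t\overline{\mathcal M}).\tag{12}$$

Put $\mathcal N=\ker(N:\mathcal P\to\mathcal P(-1))$ and $\mathcal N'=W_{n+k+1}\mathcal N$. By (10) and (M2), $H^{-1}i_o^*\mathcal N'$ embeds in $W_{n+k}\ker(N|H_o)$. As in Step 4, this gives (12) with $h(\phi_t\mathcal N')$ as the last term.

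For $\overline{\mathcal M}$ along $s=0$, the map can is an isomorphism. Hence $\mathcal N\cong\ker(\mathrm{var})$. By (M1), this is the largest submodule of $\overline{\mathcal M}$ supported on $\{s=0\}$. Since $\phi_t$ is exact, $\phi_t\mathcal N'$ embeds in $\phi_t\overline{\mathcal M}$. This proves (12) and completes the proof of Theorem A. ∎

## 7. Sharpness

**The condition on $k-l$.** The following spectral data for surface singularities are classical [AGV].

| Singularity | Spectral numbers in $(1,2)$ | Pairs over $1$ and $2$ |
|---|---|---|
| $E_{12}$ | 10 | none |
| $T_{2,3,7}$ | 9 | $(1,1),\ (2,-1)$ |
| $T_{2,3,6}$ | 8 | $(1,0),\ (2,0)$ |

The family $x^2+y^3+z^7+uxyz$ deforms $E_{12}$ to $T_{2,3,7}$. For $k\ge1$ and $l\le-2$, the count in $D(1;k,l)$ rises from $10$ to $11$. This covers every value $k-l\ge3$, and also the closed interval $[1,2]$.

The family $x^2+y^3+z^7+xyz+uz^6$ deforms $T_{2,3,7}$ to $T_{2,3,6}$. The count in $D(1;0,-1)$ rises from $9$ to $10$. This covers $k-l=1$.

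**Open intervals at infinity.** Consider
$$P=(x^2+1)(y^2+1),\qquad P_u=x^2+y^2+xy(x+y)+ux^2y^2.$$
For $P$, and for $P_u$ with $u\neq0,\frac14$, the general fibre is a genus one curve of bidegree $(2,2)$ in $\mathbb P^1\times\mathbb P^1$ with four fixed points removed. After resolving the base points of the pencil, the fibre over $\infty$ has Kodaira type $I_1^*$. So in both cases the spectrum at infinity is
$$\{\tfrac12,1,1,1,\tfrac32\},$$
and $r^\infty(\frac12)=1$. Three of these numbers lie in $(\frac12,\frac32)$.

The fibre $P^{-1}(0)$ has four nodes, each with spectral number $1$. So the term $r_P^\infty$ in Theorem C cannot be dropped, and with it the inequality is an equality.

The spectrum at infinity of $P_0$ is that of its cubic part, namely $\{\frac23,1,1,\frac43\}$. All four numbers lie in $(\frac12,\frac32)$. So Theorem B is false for open intervals.

Thus the eigenvalue hypothesis of [BNR] can be deleted from their local theorem, but not from either of their global theorems.
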